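\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\sech}{sech}

\title{An Implicit Solver for Linear Systems with a Nearly Optimal Trade-off between Storage and Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Solvers that read a linear system one equation at a time tend to sit at one of two extremes. Sketching and orthogonalization methods are insensitive to conditioning, but store about $d^2$ numbers for $d$ unknowns. Methods such as randomized Kaczmarz store a few vectors, but slow down polynomially with the condition number. In this work, we determine what is possible in between. For every $1\le p\le d$, we give a randomized procedure that solves a linear system or least squares problem in $p$ passes with $O(d^2L/p)$ bits of storage. The word length $L$ is logarithmic in the dimensions, the entries, the condition number and the inverse accuracy. We also prove that every $p$-pass algorithm needs $d^{2-o(1)}/p$ bits, already for $L=O(\log d)$.

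The procedure certifies its output, and it runs in polynomial time when $p\ge 21\sqrt d$. For fewer passes, it uses an exhaustive search between two of the passes. As consequences, we obtain (1) limited-memory solvers for streams of random sketches whose cost depends only logarithmically on the condition number, and (2) a least squares solver that takes $\nnz(A)+d^3$ bit operations and $d$ bits of working storage, up to powers of $L$.
\end{abstract}

\section{Introduction}
Random sketching reduces a tall linear system in $d$ unknowns to a nearly square one, but the reduced system still has to be stored. \citet{patel2019} proposed generating the sketched equations one at a time and solving them as they arrive. Their complete orthogonalization method terminates once the equations span the row space, whatever the condition number $\kappa$, at the price of a $d\times d$ projector. Dropping the projector gives base methods such as randomized Kaczmarz \citep{strohmer2009}, whose iteration counts grow polynomially with $\kappa$. Between the two, they placed methods that keep $m$ vectors, and left these unanalyzed. This raises a question that does not depend on any particular iteration: \textit{with room for $m$ vectors, how often must an ill-conditioned system be read in order to solve it?} \citet{sharan2019} pose a closely related question for data held in read-only memory.

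In exact arithmetic, block Krylov methods suggest the answer $d/m$. However, that count hides the cost of the numbers. The known finite-precision analyses of block Krylov solvers use roughly $d/m$ words per entry \citep{peng2021,nie2022}, so that $m$ vectors again fill $d^2$ words. With short words, the guarantees for conjugate gradients revert to a polynomial dependence on $\kappa$ \citep{greenbaum1989,musco2018}. We know of no earlier method that solves all polynomially conditioned systems with both $d^{2-c}$ bits and $d^{1-c}$ passes, for any $c>0$.

In this work, we show that $O(d/m)$ passes suffice with $O(m)$ vectors of short words, and that no algorithm does substantially better. We do not analyze partial orthogonalization, but replace it. Our main observation is that, after regularizing and scaling, a small random change of the right-hand side can make the solution an \textit{integer} vector. Such a vector can be generated digit by digit, keeping only its leading digits. The required change is a short vector in an $m$-dimensional lattice, and a small sketch of $O(d/m)$ digits determines this lattice.

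Several ingredients come from earlier work. Generating a solution digit by digit is the lifting method of \citet{dixon1982}. \citet{kelner2026} recently solved square systems in about $d\nnz(A)\log(\kappa/\epsilon)$ bit operations, and we credit to that work the device of regularizing the normal equations so that lifting needs no modular inverse. Applied directly, this device takes about $d$ passes and produces $d^2$ digits. \citet{liu2025} solve integer systems in nearly linear space and about $d^2\nnz(A)$ bit operations, with no assumption on $\kappa$. We follow them in clearing denominators first and then keeping only leading digits. Our case $m=1$ is close to a combination of these two works, and our main contribution is the full range of $m$. There, the procedure is an integer analogue of the block Wiedemann method over finite fields \citep{coppersmith1994}.

As for lower bounds, quadratic storage is known to be necessary for regression in one pass \citep{clarkson2009,dagan2019}. Quadratic communication is necessary for testing singularity over finite fields \citep{sun2012}. The bounds of \citet{braverman2020} and \citet{derezinski2026} apply to algorithms restricted to matrix-vector products. Our bound allows arbitrary computation and any number of passes. It reduces from the Gap-Hamming problem, which \citet{meyer2021} used for trace estimation.

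To summarize, our contributions are as follows.
\begin{enumerate}
\item First, we solve least squares problems in $p$ passes with $O(d^2L/p)$ bits, for every $p\le d$ (Theorem~\ref{thm:upper} and Corollary~\ref{cor:passes}).
\item Second, we prove that $d^{2-o(1)}/p$ bits are necessary (Theorem~\ref{thm:lower}). Together, these results settle the trade-off for polynomially conditioned problems up to a factor $d^{o(1)}$.
\item Finally, we carry the procedure over to streams of random sketches (Proposition~\ref{prop:sketch}), and we remove the quadratic storage from input-sparsity least squares (Proposition~\ref{prop:tall}).
\end{enumerate}

Section~\ref{sec:procedure} develops the procedure and Section~\ref{sec:theory} analyzes it. Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:access} treats other ways of accessing the system, and Section~\ref{sec:conclusion} concludes.

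\section{Our Procedure}\label{sec:procedure}
We fix the problem and the cost model (Section~\ref{sec:overview}), motivate the steps of the procedure (Section~\ref{sec:heuristic}), and then state it (Section~\ref{sec:algorithm}).

\subsection{A Brief Overview}\label{sec:overview}
Let $A\in\Z^{n\times d}$ be nonzero and let $b\in\Z^n$, with all entries at most $\beta$ in absolute value. Fixed-point data are covered by scaling. Let $r$ be the rank of $A$, and let $\kappa$ be a known upper bound on the ratio of its largest to its smallest nonzero singular value. We assume neither consistency nor full rank. Given $\epsilon\in(0,1/2]$, we seek $\hat x$ with
\begin{equation}\label{eq:goal}
\norm{\hat x-x^*}_2\le\epsilon\norm{x^*}_2,\qquad x^*=A^\dagger b.
\end{equation}
A \textit{pass} presents each row of $[A\ \ b]$ once. In our upper bounds, \textit{storage} counts every bit that the algorithm holds, including scratch space, retained random bits and the output.

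Let $R$ be the smallest power of four with
\begin{equation}\label{eq:R}
R\ge 64\,n(d+4)^2\beta^2\kappa^2/\epsilon,\qquad\text{and let}\qquad L=\log_2R.
\end{equation}
The notation $\Ot$ hides powers of $L$, a prime denotes transposition, and $\norm{\cdot}_\infty$ of a matrix is its largest absolute row sum. Put $H=A'A$ and $g=A'b$. One pass computes $g$. One pass also computes $HY=\sum_ia_i(a_i'Y)$ for a stored matrix $Y$, where the $a_i'$ are the rows of $A$, in any order. If $g=0$, we return $x^*=0$. Otherwise, we aim for the regularized solution
\[
x_R=(H+R^{-1}I)^{-1}g=RM^{-1}g,\qquad M=I+RH.
\]

\begin{lemma}\label{lem:ridge}
If $g\ne0$ and $\norm{\hat x-x_R}_2\le3d/R$, then \eqref{eq:goal} holds.
\end{lemma}
\begin{proof}
Since $\norm{A}_2\ge1$, the nonzero eigenvalues of $H$ are at least $\kappa^{-2}$. We have $x^*-x_R=M^{-1}x^*$, and $x^*$ lies in the range of $H$. Hence, $\norm{x^*-x_R}_2\le\kappa^2\norm{x^*}_2/R$. Moreover, $\norm{x^*}_2\ge\norm{g}_2/\norm{H}_2\ge1/(nd\beta^2)$. The relative error is therefore at most $(\kappa^2+3nd^2\beta^2)/R\le\epsilon$.
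\end{proof}

The procedure and its core analysis use only the following properties:
\begin{equation}\label{eq:standing}
\begin{gathered}
H\in\Z^{d\times d}\text{ is symmetric positive semidefinite of rank }r,\qquad g\in\Z^d,\\
\norm{H}_\infty<R,\qquad\norm{g}_\infty<R,\qquad R\ge64(d+4)^2\text{ is a power of two.}
\end{gathered}
\end{equation}
These give $\norm{M^{-1}}_2\le1$, $\norm{M}_\infty\le R^2$ and $\det M\le R^{2r}$. Also, $M\equiv I\pmod R$, so $M$ is invertible modulo every power of $R$.

\subsection{A Heuristic Derivation}\label{sec:heuristic}
\paragraph{Generating Digits.} Suppose that a right-hand side is given as $\sum_iR^if_i$ with $f_i\in\Z^d$. Starting from $\rho_0=0$, a \textit{lifting step} is
\begin{equation}\label{eq:lift}
y_i=(\rho_i+f_i)\bmod R,\qquad \rho_{i+1}=\frac{\rho_i+f_i-y_i}{R}-Hy_i,
\end{equation}
where residues are taken entrywise in $[-R/2,R/2)$. Each step costs one pass. The $y_i$ are the digits of the solution modulo powers of $R$, least significant first. If the solution is an integer vector, the expansion ends, and its last few digits approximate the solution. Otherwise, a few digits are of no direct use.

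\paragraph{Making the Solution Integral.} Multiplying $g$ by $\det M$ gives an integer solution, but this multiplier has up to $2r$ digits, and each digit costs a pass. Instead, take $V\in\Z^{d\times m}$ whose first column is close to a large multiple of $g$, and consider the lattice
\[
\Lambda(V)=\{z\in\Z^m:Vz\in M\Z^d\}.
\]
Its index in $\Z^m$ is at most $\det M$. For random $V$, we may hope that this index is shared evenly among the $m$ directions. Then $\Lambda(V)$ contains a vector with $O(1+r/m)$ digits that points almost along $e_1$. The corresponding right-hand side is almost a multiple of $g$ and has an integer solution.

\paragraph{Sketching the Digits.} To learn $\Lambda(V)$, we lift all $m$ columns of $V$ at once. Their digits would fill about $dr$ words, so we keep only their products with a second random matrix that has $m+4$ columns. We will show that the short relations in this sketch are exactly those of $V$.

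\subsection{The Algorithm}\label{sec:algorithm}
\noindent\textbf{Algorithm 1.} The parameters are integers $1\le m\le d$ and $1\le h\le\lceil2d/m\rceil$. Set $k=3h+22$ and $t=2h+15$.
\begin{enumerate}
\item \textit{Sample.} Draw $E\in\Z^{d\times m}$ and $U\in\Z^{d\times(m+4)}$ with independent entries that are uniform on $\{0,\ldots,R^3-1\}$. Set $V=E+R^5ge_1'$.
\item \textit{Sketch.} Run $k$ lifting steps for all columns of $V$ simultaneously, with $f_0$ equal to the column and $f_i=0$ for $i>0$. Let $Y_i\in\Z^{d\times m}$ hold the digits from step $i$. Accumulate $\hat F=\sum_{i<k}R^iU'Y_i\bmod R^k$, discarding each $Y_i$ after use.
\item \textit{Reduce.} Look for $m$ linearly independent vectors of Euclidean norm at most $R^{2h+11}$ in the lattice
\[
\mathcal L=\{(z,s)\in\Z^m\times\Z^{m+4}:s\equiv\hat Fz\pmod{R^k}\}.
\]
Let $Z\in\Z^{m\times m}$ have their $z$-parts as columns. Report failure if no such vectors are found or if $Z$ is singular. Otherwise, set $\hat z=Z\lfloor R^tZ^{-1}e_1\rceil$, where $\lfloor\cdot\rceil$ rounds each entry to a nearest integer.
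\item \textit{Solve.} Write $\hat z=\sum_{i=0}^tR^iz_i$ with $z_i\in\Z^m$ and $\norm{z_i}_\infty<R$, and let $z_i=0$ for $i>t$. Run $t+7$ lifting steps with $f_i=Vz_i$, keeping only the last four digit vectors.
\item \textit{Check.} If $\rho_{t+7}=0$, return $\hat x=\sum_{i=t+3}^{t+6}R^{\,i-t-4}y_i$. Otherwise, report failure.
\end{enumerate}

\section{Termination Theory}\label{sec:theory}
In Section~\ref{sec:core}, we show that Algorithm~1 never returns an inaccurate vector, and that it is likely to return one when $h\ge2r/m$. In Section~\ref{sec:costs}, we account for its resources.

\subsection{Core Results}\label{sec:core}
Throughout, we assume \eqref{eq:standing}. The entries of $V$ are at most $R^6$ in absolute value, so $\norm{V}_2\le dR^6$. We begin with the deterministic part of the analysis.

\begin{lemma}\label{lem:lift}
Suppose that $\norm{f_i}_\infty\le R^8$ in \eqref{eq:lift}. For every $\ell\ge0$, we have $\rho_\ell\in\Z^d$, $\norm{\rho_\ell}_\infty\le R^8$, and
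\begin{equation}\label{eq:invariant}
\sum_{i<\ell}R^if_i=M\sum_{i<\ell}R^iy_i+R^\ell\rho_\ell,\qquad \Big\Vert\sum_{i<\ell}R^iy_i\Big\Vert_\infty\le\frac23R^\ell.
\end{equation}
\end{lemma}
\begin{proof}
The choice of $y_i$ makes $\rho_{i+1}$ integral. Inductively, $\norm{\rho_{i+1}}_\infty\le2R^7+1+R^2\le R^8$. For the identity, multiply $R\rho_{i+1}=\rho_i+f_i-My_i$ by $R^i$ and sum over $i<\ell$. The last bound follows from $\norm{y_i}_\infty\le R/2$ and $R\ge4$.
\end{proof}

\begin{proposition}\label{prop:sound}
Suppose that Step~3 does not report failure. Then any returned vector satisfies $\norm{\hat x-x_R}_2\le3d/R$. Moreover, a vector is returned whenever $\hat z\in\Lambda(V)$.
\end{proposition}
\begin{proof}
The columns of $Z$ have norm at most $R^{2h+11}$, so
\begin{equation}\label{eq:round}
\norm{\hat z-R^te_1}_2\le\frac m2R^{2h+11}\le R^{t-3}.
\end{equation}
In particular, $\norm{\hat z}_2\le2R^t$, so the expansion in Step~4 exists. Also, $\norm{Vz_i}_\infty\le mR^7\le R^8$. With $y=\sum_{i<t+7}R^iy_i$, Lemma~\ref{lem:lift} gives
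\begin{equation}\label{eq:last}
V\hat z=My+R^{t+7}\rho_{t+7}.
\end{equation}
If a vector is returned, then $y=M^{-1}V\hat z$, and therefore
\[
R^{-t-4}y-x_R=M^{-1}\left(R^{-4}Ee_1+R^{-t-4}V(\hat z-R^te_1)\right).
\]
By \eqref{eq:round}, the right side has norm at most $\sqrt d/R+d/R$. By \eqref{eq:invariant}, the discarded digits contribute $\norm{R^{-t-4}y-\hat x}_2\le\sqrt d/R$. This proves the first claim.

Now let $\hat z\in\Lambda(V)$. Then $\bar y=M^{-1}V\hat z$ is an integer vector with $\norm{\bar y}_\infty\le2dR^{t+6}\le R^{t+7}/4$. Since $M$ is invertible modulo $R^{t+7}$, \eqref{eq:last} shows that $y\equiv\bar y\pmod{R^{t+7}}$. On the other hand, $\norm{y-\bar y}_\infty\le(2/3+1/4)R^{t+7}<R^{t+7}$. Thus, $y=\bar y$ and $\rho_{t+7}=0$.
\end{proof}

We next show that random elements of a finite abelian group have a full set of short relations, whatever the structure of the group. We use the transference theorem of \citet{banaszczyk1993}. It states that, if every nonzero vector in the dual of a full-rank lattice $\Lambda\subset\R^s$ has norm at least $\eta$, then $\Lambda$ contains $s$ linearly independent vectors of norm at most $s/\eta$.

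\begin{lemma}\label{lem:relations}
Let $\gamma_1,\ldots,\gamma_s$ be independent and uniform in a finite abelian group $G$. With probability at least $15/16$, the lattice $\Lambda=\{z\in\Z^s:\sum_jz_j\gamma_j=0\}$ contains $s$ linearly independent vectors of norm at most $48s|G|^{1/s}$.
\end{lemma}
\begin{proof}
Let $\eta=(16|G|)^{-1/s}/3$, and suppose that the dual of $\Lambda$ contains some $\xi\ne0$ with $\norm{\xi}_2\le\eta$. The map $z\mapsto\xi'z\bmod1$ is a character of $\Z^s/\Lambda$, which we identify with the subgroup generated by the $\gamma_j$. It extends to a character $\chi:G\to\R/\Z$ with $\chi(\gamma_j)=\xi_j\bmod1$. If $\chi$ has order $q$, then some $\xi_j$ is a nonzero multiple of $1/q$, so $q\ge1/\eta$.

Now fix any character $\chi$ of order $q\ge1/\eta$. The values $\chi(\gamma_j)$ are independent and uniform on $q^{-1}\Z/\Z$. Each lies within $\eta$ of zero with probability at most $(2\eta q+1)/q\le3\eta$. There are $|G|$ characters, so a vector $\xi$ as above exists with probability at most $|G|(3\eta)^s=1/16$. When none exists, transference gives the claim, since $s/\eta\le48s|G|^{1/s}$.
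\end{proof}

We apply this to $G=\Z^d/M\Z^d$, which has $\det M\le R^{2r}$ elements. Define $\Lambda(U)\subset\Z^{m+4}$ in the same way as $\Lambda(V)$, and let
\begin{equation}\label{eq:F}
F=U'M^{-1}V,\qquad\text{so that}\qquad\norm{F}_2\le(d+4)^2R^9\le R^{10}/64.
\end{equation}

\begin{lemma}\label{lem:good}
Let $h\ge2r/m$. With probability at least $3/4$, all of the following hold.
\begin{enumerate}
\item $\Lambda(V)$ contains $m$ linearly independent vectors of norm at most $R^{h+1}$.
\item $\Lambda(U)$ contains $m+4$ linearly independent vectors of norm at most $R^{h+1}$.
\item If $z\in\Z^m$ and $Fz\in\Z^{m+4}$, then $z\in\Lambda(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $M$ is symmetric, the pairing $\langle u,v\rangle=u'M^{-1}v\bmod1$ is well defined on $G\times G$. Hence, the three statements depend only on the classes in $G$ of the columns of $U$ and $V$.

These classes are nearly uniform. Indeed, the integer points of $M[0,1)^d$ represent each class once, and their entries are at most $R^2$ in absolute value. Adding an independent, uniformly chosen such point to a column makes its class exactly uniform. It changes the law of the column by at most $dR^2/R^3$ in total variation. Thus, at a cost of $(2m+4)d/R\le1/32$ in probability, we may assume that all classes are independent and uniform.

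For $s\in\{m,m+4\}$, we have $48s|G|^{1/s}\le48(d+4)R^h\le R^{h+1}$. By Lemma~\ref{lem:relations}, each of the first two statements fails with probability at most $1/16$.

For the third, condition on $V$, and let $G_V$ be the subgroup generated by its columns. If the statement fails, then a nonzero element of $G_V$ pairs to zero with every column of $U$. Passing to a multiple, we may assume that this element has prime order $q$. As $G_V$ has $m$ generators, it has at most $q^m$ elements of order $q$. For each such $v$, the homomorphism $u\mapsto\langle u,v\rangle$ is nonzero, because $M^{-1}v\notin\Z^d$. It therefore vanishes at a uniform $u$ with probability $1/q$. So the third statement fails with probability at most $\sum_{q\ge2}q^mq^{-(m+4)}<1/12$.

Finally, $1/32+1/16+1/16+1/12<1/4$.
\end{proof}

The short relations of $U$ now let us pass from congruences to equalities.

\begin{proposition}\label{prop:lattice}
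On the event of Lemma~\ref{lem:good}, $\mathcal L$ contains $m$ linearly independent vectors of norm at most $R^{h+11}$. Moreover, every $(z,s)\in\mathcal L$ of norm at most $R^{2h+11}$ satisfies $s=Fz$ and $z\in\Lambda(V)$.
\end{proposition}
\begin{proof}
Let $X=\sum_{i<k}R^iY_i$. All congruences in this proof are modulo $R^k$. By Lemma~\ref{lem:lift}, $MX\equiv V$, and by definition, $\hat F\equiv U'X$.

If $z\in\Lambda(V)$, then $Xz\equiv M^{-1}Vz$, so $(z,Fz)\in\mathcal L$. By \eqref{eq:F}, this vector has norm at most $R^{10}\norm{z}_2$. The first claim follows from the first statement of Lemma~\ref{lem:good}.

Now take $(z,s)$ as in the second claim. Let $c\in\Lambda(U)$ have norm at most $R^{h+1}$, and write $Uc=Mf$ with $f\in\Z^d$. Then
\[
c's\equiv c'U'Xz=f'MXz\equiv f'Vz=c'Fz.
\]
Thus, $c'(s-Fz)$ is an integer multiple of $R^k$. However,
\[
|c'(s-Fz)|\le R^{h+1}(1+R^{10}/64)R^{2h+11}<R^{3h+22}=R^k,
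\]
so it is zero. Since this holds for $m+4$ linearly independent vectors $c$, we have $s=Fz$. The third statement of Lemma~\ref{lem:good} now gives $z\in\Lambda(V)$.
\end{proof}

\subsection{Storage, Passes and Time}\label{sec:costs}
We carry out Step~3 either by exhaustive search or by the LLL algorithm. For the latter, we need three facts from \citet[Propositions 1.12 and 1.26, and the proof of the latter]{lenstra1982}. Let the input be a basis of a full-rank lattice in $\Z^N$ with $B$-bit entries, where $B\ge\log N$.
\begin{enumerate}
\item The first $m$ output vectors are at most $2^{(N-1)/2}$ times as long as the longest of any $m$ linearly independent lattice vectors.
\item The algorithm performs $O(N^4B)$ arithmetic operations on $O(NB)$-bit integers.
\item At every moment, all basis vectors except at most one have $O(B)$-bit entries.
\end{enumerate}

\begin{theorem}\label{thm:upper}
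Let $1\le m\le d$ and $h=\lceil2d/m\rceil$. Algorithm~1 can be implemented with at most $10d/m+50$ passes and $O(mdL)$ bits of storage. It returns a vector with probability at least $3/4$, and any vector that it returns satisfies \eqref{eq:goal}. If $m\le\sqrt d$, it also runs in time polynomial in $n$, $d$ and $L$.
\end{theorem}
\begin{proof}
Accuracy follows from Proposition~\ref{prop:sound} and Lemma~\ref{lem:ridge}. On the event of Lemma~\ref{lem:good}, Proposition~\ref{prop:lattice} shows that the vectors sought in Step~3 exist. It also shows that any such vectors have the form $(z,Fz)$ with $z\in\Lambda(V)$. Their $z$-parts are then linearly independent, and $\hat z\in\Lambda(V)$. By Proposition~\ref{prop:sound}, a vector is returned.

Including the pass that computes $g$, there are $1+k+(t+7)=5h+45\le10d/m+50$ passes.

By Lemma~\ref{lem:lift}, the lifting states, the partial sums within a pass, $U$ and $V$ consist of $O(md)$ integers of $O(L)$ bits. The objects $\hat F$, $Z$ and $\hat z$ consist of $O(m^2)$ integers of $O(hL)$ bits. Since $mh\le3d$, both amounts are $O(mdL)$ bits.

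It remains to bound the workspace of Step~3. Exhaustive search runs through the integer vectors of norm at most $R^{2h+11}$, holding one at a time. It keeps those that lie in $\mathcal L$ and are independent of the ones already kept, until it has $m$. Independence is tested with a Gram determinant, and the entries of $Z^{-1}e_1$ are found one at a time by Cramer's rule. These determinants have order $O(m)$ and, by Hadamard's inequality, values of $O(mhL)$ bits. We compute them modulo one small prime at a time and apply Chinese remaindering. This takes polynomial time per determinant and $O(m^2L+mhL)$ bits.

Finally, suppose that $m+2\le hL$, which holds if $m\le\sqrt d$. Apply LLL to the basis of $\mathcal L$ given by the columns of
\[
\begin{bmatrix}I&0\\ \hat F&R^kI\end{bmatrix},
\]
so that $N=2m+4$ and $B=O(hL)$. Since $2^{(N-1)/2}\le R^h$, Proposition~\ref{prop:lattice} shows that, on the same event, the first $m$ output vectors have norm at most $R^{2h+11}$. By the second and third facts above, the current basis always fits in $O(N^2B)=O(mdL)$ bits. We do not store the Gram--Schmidt coefficients or squared lengths. Each is a quotient of two minors of the Gram matrix of the current basis, and we recompute it as above when it is needed. The running time remains polynomial.
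\end{proof}

\begin{corollary}\label{cor:passes}
For every $1\le p\le d$, \eqref{eq:goal} can be achieved with probability at least $3/4$ in $p$ passes and with $O(d^2L/p)$ bits. The running time is polynomial if $p\ge21\sqrt d$.
\end{corollary}
\begin{proof}
If $p\ge100$, take $m=\lceil20d/p\rceil\le21d/p$. If $p<100$, store $H$ and $g$ in one pass, and run Algorithm~1 on the stored data with $m=1$.
\end{proof}

\begin{remark}
The length of the sketch need not be fixed in advance. Run Algorithm~1 with exhaustive search and fresh randomness for $h=1,2,4,\ldots$, capped at $\lceil2d/m\rceil$, until it returns. Each attempt with $h\ge2r/m$ succeeds with probability at least $3/4$. The expected number of passes is therefore $O(1+r/m)$, without knowledge of $r$, and the answer is always accurate.
\end{remark}

\begin{remark}\label{rem:poly}
For $m>\sqrt d$, enlarging $R$ until $L\ge m(m+2)/d$ restores the condition $m+2\le hL$. This gives polynomial time and $O(d/m)$ passes for every $m$, at the price of $O(m^3)$ additional bits.
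\end{remark}

\section{Lower Bound Theory for Arbitrary Solvers}\label{sec:lower}
We now show that Corollary~\ref{cor:passes} is nearly optimal. Here, the rows arrive in the same order in every pass. An algorithm may perform arbitrary computations, provided that it carries at most $S$ bits from one row to the next and produces its output from its final state.

\begin{theorem}\label{thm:lower}
Fix $\delta>0$ and let $d$ be sufficiently large. Consider nonsingular $d\times d$ integer systems whose entries and condition numbers are at most $d^{130}$ in magnitude. Suppose that a randomized algorithm with $p$ passes and $S$ bits achieves \eqref{eq:goal} for $\epsilon=1/2$, with probability at least $2/3$, on every such system. Then $pS\ge d^{2-\delta}$.
\end{theorem}

For these systems, $L=O(\log d)$, so Corollary~\ref{cor:passes} gives $pS=O(d^2\log d)$. The proof has two parts. One solve of a slightly larger system decides whether a symmetric matrix has at least $k$ positive eigenvalues (Section~\ref{sec:count}). For a random $N\times N$ matrix, this count detects a change of nearly $1/N$ in the variance of the entries, which is expensive to detect by communication (Section~\ref{sec:reduction}). The notation below is independent of that in Algorithm~1.

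\subsection{Counting Eigenvalues with One Solve}\label{sec:count}
We begin with a standard quadrature approximation of the step function, in the tradition of \citet{newman1964}. Let $N$ be large, and set $\eta=1/(2\ln N)$, $J=\lceil46\ln^2N\rceil$ and $\alpha_j=e^{j\eta}$. Define
\[
\phi(x)=\frac12+\frac\eta\pi\sum_{|j|\le J}\frac{\alpha_jx}{x^2+\alpha_j^2}.
\]

\begin{lemma}\label{lem:step}
If $N^{-3}\le|x|\le N^3$, then $|\phi(x)-\mathbf 1[x>0]|\le N^{-19}$.
\end{lemma}
\begin{proof}
For $x=\pm e^u$, we have $\phi(x)=\frac12\pm\frac{\eta}{2\pi}\sum_{|j|\le J}\sech(u-j\eta)$. By Poisson summation,
\[
\frac\eta\pi\sum_{j\in\Z}\sech(u-j\eta)=1+2\sum_{l\ge1}\frac{\cos(2\pi lu/\eta)}{\cosh(\pi^2l/\eta)}=1+O(N^{-2\pi^2}).
\]
The terms with $|j|>J$ contribute $O(e^{|u|-J\eta})=O(N^{-20})$. The claim follows because $2\pi^2>19$.
\end{proof}

Let $W\in\R^{N\times N}$ be symmetric, let $1\le k\le N$, and let $\Gamma\in\R^{N\times k}$ have independent standard normal entries. Put
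\[
D_j=\begin{bmatrix}W&\alpha_jI\\ \alpha_jI&-W\end{bmatrix},\qquad Q=\begin{bmatrix}I\\0\end{bmatrix}\in\R^{2N\times N}.
\]
Let $C$ be the matrix that maps $\xi=(c,(y_j)_{|j|\le J})$, where $c\in\R^k$ and $y_j\in\R^{2N}$, to the residuals
\[
r_j=D_jy_j-Q\Gamma c\quad(|j|\le J),\qquad r_*=\frac12\Gamma c+\frac\eta\pi\sum_{|j|\le J}\alpha_jQ'y_j.
\]
This matrix has $O(N\ln^2N)$ rows and columns, and it is an affine function of $W$.

\begin{lemma}\label{lem:count}
Suppose that all eigenvalues of $W$ have absolute value in $[N^{-3},N^3]$. With probability $1-o(1)$, we have $\sigma_{\min}(C)\le N^{-18}$ if $W$ has fewer than $k$ positive eigenvalues, and $\sigma_{\min}(C)\ge N^{-6}$ otherwise.
\end{lemma}
\begin{proof}
The matrix $D_j^2$ is block diagonal with blocks $W^2+\alpha_j^2I$. Hence, $\Vert D_j^{-1}\Vert_2\le\min\{N^3,1/\alpha_j\}$ and $Q'D_j^{-1}Q=W(W^2+\alpha_j^2I)^{-1}$. Eliminating the $y_j$ gives
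\begin{equation}\label{eq:eliminate}
r_*=\phi(W)\Gamma c+\frac\eta\pi\sum_{|j|\le J}\alpha_jQ'D_j^{-1}r_j.
\end{equation}
Let $P$ project onto the positive eigenspace of $W$. By Lemma~\ref{lem:step}, $\norm{\phi(W)-P}_2\le N^{-19}$. With probability $1-o(1)$, we also have $\norm{\Gamma}_2\le N$.

If $P$ has rank less than $k$, choose a unit vector $c$ with $P\Gamma c=0$, and choose the $y_j$ so that every $r_j=0$. Then $\norm{\xi}_2\ge1$ and $\norm{C\xi}_2=\norm{r_*}_2\le N^{-18}$.

If $P$ has rank at least $k$, then, in an eigenbasis of $W$, the matrix $P\Gamma$ contains a $k\times k$ standard normal matrix. The inverse of such a matrix has norm exceeding $N$ with probability at most $2.35\sqrt k/N$ \citep{sankar2006}. So we may assume that $\sigma_{\min}(\phi(W)\Gamma)\ge1/(2N)$. Suppose that $\norm{C\xi}_2\le1$. By \eqref{eq:eliminate}, $\norm{\phi(W)\Gamma c}_2\le1+\eta(2J+1)/\pi=O(\ln N)$. Thus, $\norm{c}_2=O(N\ln N)$, and $\norm{y_j}_2\le N^3(1+N\norm{c}_2)=O(N^5\ln N)$ for each $j$. It follows that $\norm{\xi}_2\le N^6$.
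\end{proof}

\subsection{The Main Reduction}\label{sec:reduction}
We use two published results.

\paragraph{Gap-Hamming.} Alice holds $u\in\{\pm1\}^\nu$ and Bob holds $v\in\{\pm1\}^\nu$, with $|u'v|\ge\sqrt\nu$. Any protocol with shared randomness that finds the sign of $u'v$ with probability at least $3/5$ communicates $\Omega(\nu)$ bits, however many rounds it uses \citep{chakrabarti2012}. $\quad\blacksquare$

\paragraph{Eigenvalue Rigidity.} Let $T$ be a real symmetric $N\times N$ matrix. Suppose that its entries on and above the diagonal are independent, have mean zero and variance one, and are bounded by $3$. Let $k=\lceil N/4\rceil$, and let $\gamma$ be the point with mass $k/N$ to its right under the semicircle law on $[-2,2]$. For each fixed $\delta>0$, the $k$th largest eigenvalue of $T/\sqrt N$ is within $N^{-1+\delta}$ of $\gamma$ with probability $1-o(1)$, uniformly over such distributions \citep[Theorem 2.2]{erdos2012}. Note that $\gamma$ tends to a positive constant. $\quad\blacksquare$

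\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\delta<1$. Let $N=\lfloor c_0d/\ln^2d\rfloor$ for a small absolute constant $c_0>0$, and let $\nu=\lfloor N^{2-\delta/2}\rfloor$. Given a Gap-Hamming instance, put $\varrho=u'v/\nu$, so that $|\varrho|\ge N^{-1+\delta/4}$. All random choices below are shared.

First, we encode the sign of $\varrho$ in an eigenvalue count. For each $i\le j$, draw an independent uniform index $l\in\{1,\ldots,\nu\}$ and an independent uniform sign $s$. Set
\[
X_{ij}=X_{ji}=2su_l/\sqrt N,\qquad Y_{ij}=Y_{ji}=sv_l/\sqrt N.
\]
Alice knows $X$ and Bob knows $Y$. The entries of $X+Y$ have mean zero and variance $(5+4\varrho)/N$. By rigidity, with probability $1-o(1)$, the $k$th largest eigenvalue of $X+Y$ is
\[
\sqrt{5+4\varrho}\,\big(\gamma+O(N^{-1+\delta/8})\big).
\]
Draw $\theta$ uniformly from $[\sqrt5\gamma,\sqrt5\gamma+1/N]$, and let $W=X+Y-\theta I$. Since $|\sqrt{5+4\varrho}-\sqrt5|\ge|\varrho|/2$, on this event $W$ has at least $k$ positive eigenvalues exactly when $\varrho>0$. Moreover, $\norm{W}_2\le N^3$, and the probability that $W$ has an eigenvalue in $(-N^{-3},N^{-3})$ is at most $2/N$. Hence, Lemma~\ref{lem:count} applies.

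Second, we encode the count in the size of a solution. Let $\tau=N^{-18}$, draw a standard normal vector $f$, and consider
\[
Kz=\begin{bmatrix}0\\f\end{bmatrix},\qquad K=\begin{bmatrix}\tau I&C\\C'&-\tau I\end{bmatrix}.
\]
As $K^2$ is block diagonal, $\Vert K^{-1}\Vert_2\le N^{18}$ and $\norm{z}_2^2=f'(\tau^2I+C'C)^{-1}f$. With probability $1-o(1)$, we have $\norm{f}_2\le N$, and the component of $f$ along a least right singular vector of $C$ has magnitude at least $1/N$. Therefore, $\norm{z}_2\ge N^{17}/2$ if $\varrho<0$, and $\norm{z}_2\le N^7$ if $\varrho>0$.

Third, we divide the equations between the players. Write $K=K_1+K_2$, where $K_1$ is the part that is linear in $X$. Alice knows $K_1$, Bob knows $K_2$, and $\norm{K_1}_2=\norm{X}_2\le2\sqrt N$. With an additional unknown $\zeta$, the system becomes
\begin{equation}\label{eq:split}
K_1z-\zeta=0\quad\text{(Alice's rows)},\qquad K_2z+\zeta=\begin{bmatrix}0\\f\end{bmatrix}\quad\text{(Bob's rows)}.
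\end{equation}
Its solution has norm at least $N^{17}/2$ if $\varrho<0$, and at most $N^8$ if $\varrho>0$. Its matrix has norm at most $N^{24}$, because $\alpha_J\le2N^{23}$ and $\norm{\Gamma}_2\le N$. For a general right-hand side $(b_1,b_2)$, the solution is $z=K^{-1}(b_1+b_2)$ and $\zeta=K_1z-b_1$. So the inverse has norm at most $N^{19}$.

For small $c_0$, the system \eqref{eq:split} has at most $d$ unknowns, and Bob pads it to dimension $d$ with equations $x_i=0$. Each player then multiplies their equations by $N^{100}$ and rounds to integers. In the original scale, this perturbs the matrix and right-hand side by at most $N^{-98}$ in norm. It therefore moves the solution $x$ by at most $N^{-78}(1+\norm{x}_2)$. The resulting system has entries and condition number at most $d^{130}$.

Finally, the players simulate the solver, with Alice's rows first, by exchanging its state twice per pass. This costs at most $2pS$ bits. An output of relative error $1/2$ has norm above $N^{10}$ exactly when $\varrho<0$. The protocol thus succeeds with probability $2/3-o(1)$. We conclude that $pS=\Omega(\nu)$, which exceeds $d^{2-\delta}$ for large $d$.
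\end{proof}

\section{Common Access Patterns}\label{sec:access}
Algorithm~1 touches the data only through $g$ and products $HY$. Here, we supply these from a stream of sketches (Section~\ref{sec:stream}) and from read-only memory (Section~\ref{sec:readonly}).

\subsection{Streams of Random Sketches}\label{sec:stream}
In the setting of \citet{patel2019}, the solver receives triples $(w_i,A'w_i,b'w_i)$, where $w_i\in\R^n$ is random. We rescale each nonzero $w_i$ to unit length. The next result requires only that the $w_i$ explore $\R^n$, a condition that does not involve $A$.

\begin{proposition}\label{prop:sketch}
Suppose that $\mathbb E[w_iw_i'\mid\text{the past}]\succeq\mu I_n$ for all $i$, where $\mu\ge1/R$ is known. For every $1\le m\le d$, \eqref{eq:goal} can be achieved with probability at least $2/3$ from $O(dL/(m\mu))$ sketched equations, using $O(m(n+d)L)$ bits.
\end{proposition}
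\begin{proof}
We compute each product $HY$ exactly, in two stages. First, starting from $P_0=0$, run
\[
P_{i+1}=P_i+w_i\big((A'w_i)'Y-w_i'P_i\big).
\]
Each step multiplies the error $AY-P_i$ by $I-w_iw_i'$, so its expected squared Frobenius norm contracts by the factor $1-\mu$. Initially, this norm is $R^{O(1)}$. By Markov's inequality, after $O(L/\mu)$ steps, it is below $1/4$ except with probability $1/(2R)$. Rounding then gives the integer matrix $AY$.

Second, starting from $T_0=AY$ and $Q_0=0$, use the next sketches to run
\[
T_{i+1}=T_i-w_iw_i'T_i,\qquad Q_{i+1}=Q_i+(A'w_i)w_i'T_i.
\]
Here, $Q_i+A'T_i=HY$ throughout, and $T_i$ contracts in the same way. So rounding $Q_i$ after $O(L/\mu)$ steps gives $HY$, except with probability $1/(2R)$. The same two stages, with $b'w_i$ in place of $(A'w_i)'Y$, give $g$.

The maps $I-w_iw_i'$ do not amplify errors, and there are $R^{O(1)}$ steps. Hence, reading and computing with $O(L)$ bits per entry keeps the accumulated rounding error below $1/4$. At most $5h+45\le55d$ products are needed, so all are correct except with probability $55d/R<1/12$. The result follows from Theorem~\ref{thm:upper}.
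\end{proof}

\paragraph{Gaussian, Row and Count Sketches.} Gaussian vectors and uniformly sampled equations have $\mu=1/n$. The first rows of independent count sketch matrices with $K$ rows have $\mu\ge1/(Kn)$, by symmetry. For a square system and fixed $K$, each scheme therefore needs $O(d^2L/m)$ sketched equations with $O(mdL)$ bits. At $m=d$, this is the count of complete orthogonalization, up to the factor $L$. $\quad\blacksquare$

\subsection{Systems in Read-Only Memory}\label{sec:readonly}
Now suppose that the rows can be read in any order, and that none is zero. Only working storage is counted.

\paragraph{Sparse Systems.} Take $m=1$. There are $O(d)$ passes, each costing $\Ot(\nnz(A)+d)$ bit operations. LLL runs in dimension six on $O(dL)$-bit integers, and it costs $\Ot(d^2)$ with fast integer arithmetic. The total is $\Ot(d(\nnz(A)+d))$ bit operations with $O(dL)$ bits of storage. $\quad\blacksquare$

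\medskip
For tall systems, we apply this solver to a sample of the rows, which we represent only by indices and weights. The sampling scheme is standard: it combines the chain of regularizers of \citet{kapralov2017} with the leverage score estimates of \citet{spielman2011}.

\begin{proposition}\label{prop:tall}
Suppose that each row of $A$ has at most $s\le d$ nonzero entries. Then \eqref{eq:goal} can be achieved with probability at least $2/3$ using $\Ot(\nnz(A)+d^2s)$ expected bit operations and $\Ot(d)$ bits of storage.
\end{proposition}
\begin{proof}
For $j=0,\ldots,L$, let $\lambda_j=4^{-j}R$ and $H_j=H+\lambda_jI$, so that $x_R=H_L^{-1}g$. We construct matrices $B_j$ that consist of $\sqrt{\lambda_j}I$ and $O(dL)$ rows of $A$, weighted by powers of two of size $R^{O(1)}$, such that
\begin{equation}\label{eq:spectral}
\tfrac12H_j\preceq B_j'B_j\preceq\tfrac32H_j.
\end{equation}
Since $H\preceq RI$, no rows of $A$ are needed for $j=0$.

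Any system in $B_j'B_j$ with an $O(L)$-bit fixed-point right-hand side can be solved to accuracy $R^{-c}$, for any fixed $c$. To do so, scale it by a power of two into an integer system whose eigenvalues are at least one. Then repeat Algorithm~1, with $m=1$ and a sufficiently large fixed power of $R$ in place of $R$, until it returns. Conditions \eqref{eq:standing} hold, and both the regularization error and the error in Proposition~\ref{prop:sound} are below $R^{-c}/2$. Such a solve costs $\Ot(d^2s)$ expected bit operations and $\Ot(d)$ bits.

Given $B=B_j$, let $\tau_i=a_i'H_{j+1}^{-1}a_i$. Then $\sum_i\tau_i\le d$ and $\tau_i\ge1/(2R)$. By \eqref{eq:spectral} and $H_j/4\preceq H_{j+1}\preceq H_j$, each $\tau_i$ is within a constant factor of $\norm{B(B'B)^{-1}a_i}_2^2$. Draw a random sign matrix $\Pi$ with $O(L)$ rows, and compute $\Pi B(B'B)^{-1}$ by $O(L)$ solves. By the Johnson--Lindenstrauss lemma for sign matrices \citep{achlioptas2003}, applying this matrix to the $a_i$ gives constant-factor estimates $\hat\tau_i$ of all the $\tau_i$, except with probability $R^{-2}$. The errors of the solves are negligible, because $\tau_i\ge1/(2R)$.

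In one pass, keep row $i$ independently with probability $\pi_i$ and weight $\pi_i^{-1/2}$. Here, $\pi_i$ is the smallest power of $1/4$ that is at least $\min\{1,c_1L\hat\tau_i\}$. For a large constant $c_1$, the matrix Chernoff bound \citep[Theorem 1.1]{tropp2012} gives \eqref{eq:spectral} for $j+1$, and the scalar Chernoff bound gives $O(dL)$ rows. Each fails with probability at most $R^{-2}$. We abort if the sample or its weights exceed the stated sizes.

Finally, run $x\leftarrow x+\frac12(B_L'B_L)^{-1}(g-H_Lx)$ from $x=0$. By \eqref{eq:spectral}, an exact step contracts the error in the $H_L$-norm by the factor $2/3$. Hence, $O(L)$ steps, with solves and rounding accurate to $R^{-c}$ for a large fixed $c$, give $\norm{x-x_R}_2\le1/R$. Lemma~\ref{lem:ridge} then applies. In all, we have used $O(L)$ passes and $O(L^2)$ solves, and the failure probability is at most $3L/R^2<1/3$.
\end{proof}

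\section{Conclusion}\label{sec:conclusion}
We asked how often an ill-conditioned system must be read when only $m$ vectors can be stored. For passes over polynomially conditioned systems, the answer is $d/m$, up to a factor $d^{o(1)}$. The upper bound comes from making the solution integral and sketching its digits. The lower bound comes from the fact that one solve can count eigenvalues. In particular, a randomized solver does not need a $d\times d$ matrix to escape a polynomial dependence on the condition number.

Three matters remain open. First, for $p<21\sqrt d$, our optimal storage bound relies on an exponential-time search, and Remark~\ref{rem:poly} removes it only at a cost in storage. Second, Theorem~\ref{thm:lower} concerns passes in a fixed order. We have not shown that Proposition~\ref{prop:sketch} is optimal, or that choosing rows adaptively cannot help. Third, we have not optimized the constants or run numerical experiments, so the practical value of the procedure is untested.

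\small
\begin{thebibliography}{99}
\bibitem[Achlioptas(2003)]{achlioptas2003} D.~Achlioptas. Database-friendly random projections: Johnson--Lindenstrauss with binary coins. \textit{J. Comput. Syst. Sci.}, 66, 2003.
\bibitem[Banaszczyk(1993)]{banaszczyk1993} W.~Banaszczyk. New bounds in some transference theorems in the geometry of numbers. \textit{Math. Ann.}, 296, 1993.
\bibitem[Braverman et~al.(2020)]{braverman2020} M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth. The gradient complexity of linear regression. \textit{COLT}, 2020.
\bibitem[Chakrabarti and Regev(2012)]{chakrabarti2012} A.~Chakrabarti and O.~Regev. An optimal lower bound on the communication complexity of Gap-Hamming-Distance. \textit{SIAM J. Comput.}, 41, 2012.
\bibitem[Clarkson and Woodruff(2009)]{clarkson2009} K.~Clarkson and D.~Woodruff. Numerical linear algebra in the streaming model. \textit{STOC}, 2009.
\bibitem[Coppersmith(1994)]{coppersmith1994} D.~Coppersmith. Solving homogeneous linear equations over GF(2) via block Wiedemann algorithm. \textit{Math. Comp.}, 62, 1994.
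\bibitem[Dagan et~al.(2019)]{dagan2019} Y.~Dagan, G.~Kur, and O.~Shamir. Space lower bounds for linear prediction in the streaming model. \textit{COLT}, 2019.
\bibitem[Derezi\'nski et~al.(2026)]{derezinski2026} M.~Derezi\'nski, E.~Epperly, and R.~Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.
\bibitem[Dixon(1982)]{dixon1982} J.~Dixon. Exact solution of linear equations using $p$-adic expansions. \textit{Numer. Math.}, 40, 1982.
\bibitem[Erd\H{o}s et~al.(2012)]{erdos2012} L.~Erd\H{o}s, H.-T.~Yau, and J.~Yin. Rigidity of eigenvalues of generalized Wigner matrices. \textit{Adv. Math.}, 229, 2012.
\bibitem[Greenbaum(1989)]{greenbaum1989} A.~Greenbaum. Behavior of slightly perturbed Lanczos and conjugate-gradient recurrences. \textit{Linear Algebra Appl.}, 113, 1989.
\bibitem[Kapralov et~al.(2017)]{kapralov2017} M.~Kapralov, Y.~T.~Lee, C.~Musco, C.~Musco, and A.~Sidford. Single pass spectral sparsification in dynamic streams. \textit{SIAM J. Comput.}, 46, 2017.
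\bibitem[Kelner(2026)]{kelner2026} J.~Kelner. Solving linear systems in $\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101, 2026.
\bibitem[Lenstra et~al.(1982)]{lenstra1982} A.~Lenstra, H.~Lenstra, and L.~Lov\'asz. Factoring polynomials with rational coefficients. \textit{Math. Ann.}, 261, 1982.
\bibitem[Liu et~al.(2025)]{liu2025} Y.~Liu, H.-A.~Nguyen, and J.~Yang. Numerical linear algebra in linear space. arXiv preprint, 2025.
\bibitem[Meyer et~al.(2021)]{meyer2021} R.~Meyer, C.~Musco, C.~Musco, and D.~Woodruff. Hutch++: Optimal stochastic trace estimation. \textit{SOSA}, 2021.
\bibitem[Musco et~al.(2018)]{musco2018} C.~Musco, C.~Musco, and A.~Sidford. Stability of the Lanczos method for matrix function approximation. \textit{SODA}, 2018.
\bibitem[Newman(1964)]{newman1964} D.~Newman. Rational approximation to $|x|$. \textit{Michigan Math. J.}, 11, 1964.
\bibitem[Nie(2022)]{nie2022} Z.~Nie. Matrix anti-concentration inequalities with applications. \textit{STOC}, 2022.
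\bibitem[Patel et~al.(2019)]{patel2019} V.~Patel, M.~Jahangoshahi, and D.~A.~Maldonado. An implicit representation and iterative solution of randomly sketched linear systems. arXiv preprint, 2019.
\bibitem[Peng and Vempala(2021)]{peng2021} R.~Peng and S.~Vempala. Solving sparse linear systems faster than matrix multiplication. \textit{SODA}, 2021.
\bibitem[Sankar et~al.(2006)]{sankar2006} A.~Sankar, D.~Spielman, and S.-H.~Teng. Smoothed analysis of the condition numbers and growth factors of matrices. \textit{SIAM J. Matrix Anal. Appl.}, 28, 2006.
\bibitem[Sharan et~al.(2019)]{sharan2019} V.~Sharan, A.~Sidford, and G.~Valiant. Memory-sample tradeoffs for linear regression with small error. \textit{STOC}, 2019.
\bibitem[Spielman and Srivastava(2011)]{spielman2011} D.~Spielman and N.~Srivastava. Graph sparsification by effective resistances. \textit{SIAM J. Comput.}, 40, 2011.
\bibitem[Strohmer and Vershynin(2009)]{strohmer2009} T.~Strohmer and R.~Vershynin. A randomized Kaczmarz algorithm with exponential convergence. \textit{J. Fourier Anal. Appl.}, 15, 2009.
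\bibitem[Sun and Wang(2012)]{sun2012} X.~Sun and C.~Wang. Randomized communication complexity for linear algebra problems over finite fields. \textit{STACS}, 2012.
\bibitem[Tropp(2012)]{tropp2012} J.~Tropp. User-friendly tail bounds for sums of random matrices. \textit{Found. Comput. Math.}, 12, 2012.
\end{thebibliography}

\end{document}
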